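\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathsf{X}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\rm RCD}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{An Alt--Caffarelli--Friedman inequality for the $p$-Laplacian\\ on ${\rm RCD}(K,N)$ spaces}
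\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two nonnegative $p$-subharmonic functions with disjoint positivity sets in an $\RCD(K,N)$ space locally satisfy $u_1(x)u_2(y)\leq C\dist^2(x,y)$. Hence the product of their growth rates is monotone in the radius up to a multiplicative constant. The two functions may also have different exponents. This provides the Alt--Caffarelli--Friedman estimate for every $p\in(1,\infty)$, which was missing even in $\R^n$, and under a lower Ricci bound, where it was missing even for $p=2$. We deduce that minimizers of the two-phase Bernoulli problem, with measurable coefficients and any two exponents, are locally Lipschitz.
\end{abstract}
\tableofcontents

\section{Introduction}
We study how fast two subsolutions with disjoint supports can grow away from their common boundary. The ambient space is an $\RCD(K,N)$ space, that is, an infinitesimally Hilbertian metric measure space with Ricci curvature at least $K$ and dimension at most $N$ in the synthetic sense (see \cite{AGS14}, \cite{Gig15}, \cite{EKS15}). Nothing essential is lost by thinking of $\R^n$ on a first reading.

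The model result is due to Alt, Caffarelli and Friedman \cite{ACF84}. If $u_1,u_2\geq0$ are continuous and subharmonic in a ball of $\R^n$, vanish at its centre and satisfy $u_1u_2=0$, then
\begin{equation}
\label{eq:ACF}
r\longmapsto\frac1{r^4}\int_{B_r}\frac{|\nabla u_1|^2}{|x|^{n-2}}\de x\int_{B_r}\frac{|\nabla u_2|^2}{|x|^{n-2}}\de x
\end{equation}
is nondecreasing. The two functions therefore cannot both be steep at a small scale, and this is how Lipschitz continuity is obtained for two-phase free boundary problems. The proof separates variables and uses the Friedland--Hayman inequality \cite{FH76} for eigenvalues on the sphere. It relies both on the linearity of the equation and on the conical structure of $\R^n$.

The formula has been extended to bounded right-hand sides in \cite{CJK02}, to small balls of smooth manifolds in \cite{TZ11}, and, in parabolic form, to cones in \cite{CZZ22}. On $\RCD(K,N)$ spaces, minimizers of the one-phase Bernoulli problem are Lipschitz by \cite{CZZ21} (non-collapsed case) and \cite{Lin23}. For two phases, \cite{Lin23} shows that a minimizer is locally Lipschitz \emph{provided} one of its phases is, and records as unknown whether a formula like \eqref{eq:ACF} holds on these spaces.

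For the $p$-Laplacian the absence of a substitute for \eqref{eq:ACF} is a well-known obstacle already in $\R^n$. The closest result we know is the discrete monotonicity formula of \cite{DK18b}, which concerns minimizers in the plane with $p$ close to $2$. Lipschitz continuity of two-phase minimizers with constant coefficients was proved in \cite{DK18a} without a monotonicity formula (see also \cite{DS19}), through Euclidean regularity theory that has no counterpart under a Ricci bound. When the two phases have different exponents $p$ and $q$, minimizers are known to be H\"older continuous \cite{CKS23}, with exponent close to $1$ if $p$ is close to $q$ \cite{KS24}.

Our starting point is the Hopf--Lax method for harmonic maps, developed in \cite{ZZ18}, \cite{Gig23}, \cite{MS22}, and also used in Gennaioli's paper \cite{Gen26}. There the Laplacian bound for the Hopf--Lax regularization contains a term that cannot be controlled for a fixed value of the parameter. That term is a derivative in the parameter, and the inequality closes when the whole family is used at once. Something similar happens for the family $t\mapsto\max_{\bar B_t(z)}u$, or rather for its inverse
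\[
\delta(z,s):=\dist(z,\{u\geq s\}).
\]
If $u$ is $p$-subharmonic and the Ricci curvature is nonnegative, then formally
\begin{equation}
\label{eq:formal}
\Delta_z\delta+(p-1)\frac{\partial_s^2\delta}{(\partial_s\delta)^2}\leq0\qquad\text{on }\{\delta>0\}.
\end{equation}
For fixed $s$ this says nothing. The uncontrolled term is now a second derivative in the parameter, so instead of averaging over $s$ as in \cite{Gen26} we keep $s$ as an additional space variable. All the nonlinearity of \eqref{eq:formal} sits in this one real variable. Near a point where $\partial_s\delta=\sqrt{p-1}$, which can be arranged by rescaling $s$, the left-hand side is essentially the Laplacian of $\X\times\R$. The inequalities for two different functions can then be added, and this leads to our main result.

\begin{theorem}
\label{thm:ACF}
Let $(\X,\dist,\m)$ be an $\RCD(K,N)$ space, let $p,q\in(1,\infty)$ and set
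\[
a:=\sqrt{p-1},\qquad b:=\sqrt{q-1}.
\]
Let $u_1,u_2\geq0$ be bounded functions on $B_R(o)$ such that $u_1$ is $p$-subharmonic, $u_2$ is $q$-subharmonic and $u_1u_2=0$ $\m$-a.e. Then their upper semicontinuous representatives satisfy
\begin{equation}
\label{eq:two_point}
u_1(x)^a\,u_2(y)^b\leq C\Big(\frac{\dist(x,y)}{R}\Big)^{a+b}\|u_1\|_\infty^a\|u_2\|_\infty^b\qquad\text{for all }x,y\in B_{R/2}(o),
\end{equation}
where $C=C(N,K^-R^2,p,q)$. Consequently the function
\[
\Phi(r):=\Big(\frac1r\sup_{B_r(o)}u_1\Big)^a\Big(\frac1r\sup_{B_r(o)}u_2\Big)^b
\]
satisfies $\Phi(r)\leq C\Phi(r')$ for $0<r\leq r'\leq R$, and
\begin{equation}
\label{eq:energy_form}
\Big(\fint_{B_r(o)}|\nabla u_1|^p\de\m\Big)^{a/p}\Big(\fint_{B_r(o)}|\nabla u_2|^q\de\m\Big)^{b/q}\leq C\Phi(R)\qquad\text{for }0<r\leq R/2.
\end{equation}
\end{theorem}

This is monotonicity up to a constant that does not depend on $r'/r$, which is the property of \eqref{eq:ACF} used in Lipschitz estimates. We do not construct an exactly monotone quantity.

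If $\X=\R^n$ and $u_1,u_2$ are nonzero and homogeneous of degrees $\alpha_1,\alpha_2$, letting $r\to0$ gives a nonlinear Friedland--Hayman inequality:
\begin{equation}
\label{eq:FH}
\sqrt{p-1}\,(\alpha_1-1)+\sqrt{q-1}\,(\alpha_2-1)\geq0.
\end{equation}
For $p=q$ it reads $\alpha_1+\alpha_2\geq2$, and complementary half-spaces give equality. The ratio $a/b$ in Theorem \ref{thm:ACF} is the only possible one. Indeed, by \cite{Aro86}, the planar sector carrying a positive $p$-harmonic function of degree $\alpha$ that vanishes on its sides has opening
\[
\pi\Big(1-(\alpha-1)\big(\alpha^2-\tfrac{p-2}{p-1}\alpha\big)^{-1/2}\Big).
\]
Complementary sectors of openings $\pi(1\mp\tau)$ thus give $\alpha_1-1=\tau/a+o(\tau)$ and $\alpha_2-1=-\tau/b+o(\tau)$, and $\tau$ may have either sign.

As an application, consider the two-phase functional
\begin{equation}
\label{eq:J}
J(u;A):=\int_A|\nabla u^+|^p+|\nabla u^-|^q+\lambda_+\chi_{\{u>0\}}+\lambda_-\chi_{\{u<0\}}\de\m,
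\end{equation}
defined for $u^+\in W^{1,p}_{\rm loc}(\Omega)$ and $u^-\in W^{1,q}_{\rm loc}(\Omega)$. We call $u$ a \emph{local minimizer} if $J(u;A)\leq J(v;A)$ for every $v$ in the same class and every open $A$ with $\{u\neq v\}\Subset A\Subset\Omega$.

\begin{theorem}
\label{thm:Lipschitz}
Let $\Omega$ be an open subset of an $\RCD(K,N)$ space, let $p,q\in(1,\infty)$, and let $\lambda_\pm:\Omega\to[0,\Lambda]$ be measurable. Then every local minimizer $u$ of \eqref{eq:J} has a locally Lipschitz representative. If $B_R(o)\Subset\Omega$, then
\[
\Lip\big(u^+|_{B_{R/8}(o)}\big)^p+\Lip\big(u^-|_{B_{R/8}(o)}\big)^q\leq C\Big(\Lambda+R^{-p}\sup_{B_R(o)}(u^+)^p+R^{-q}\sup_{B_R(o)}(u^-)^q\Big),
\]
where $C=C(N,K^-R^2,p,q)$.
\end{theorem}

For $p=q=2$ this removes the extra hypothesis of \cite{Lin23}. For $\X=\R^n$ and $\Lambda=0$ it gives the optimal regularity in the transmission problem of \cite{CKS23}, for all $p$ and $q$.

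Several known ideas enter the proofs. Carrying a test function back to a level set by a Hopf--Lax formula, and cutting along the result, is how Mondino and Semola \cite{MS21} bound the Laplacian of the distance from a perimeter minimizer. Distance functions of level sets were used as supersolutions for mean curvature flow in \cite{ESS92}. The two-step argument with a concave modulus is that of Ishii and Lions \cite{IL90}; see \cite{AC13} for two-point estimates under Ricci bounds and \cite{CIL92} for inf-convolutions. The passage from Theorem \ref{thm:ACF} to Theorem \ref{thm:Lipschitz} uses De Giorgi's level set technique.

Section \ref{sec:prelim} fixes the notation and collects the results we quote. In Section \ref{sec:main} we give \eqref{eq:formal} a rigorous meaning, linearize it, and prove the two theorems.

\section{Preliminaries}
\label{sec:prelim}
From now on $(\X,\dist,\m)$ is an $\RCD(K,N)$ space with $1<N<\infty$ and ${\rm supp}\,\m=\X$, and $\kappa:=K^-$. Such a space is proper and geodesic. We write $B_r(x)$ and $\bar B_r(x)$ for open and closed balls.

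The minimal weak upper gradient $|\nabla f|$ does not depend on the Sobolev exponent \cite{GH16}, and it comes from a pointwise scalar product obeying the usual calculus rules. For Lipschitz $f$ it equals the pointwise Lipschitz constant $\lip f$ almost everywhere \cite{Che99}. The product $\X\times\R$ is $\RCD(-\kappa,N+1)$, and on it $|\nabla f|^2=|\nabla_zf|^2+|\partial_sf|^2$ (see \cite{AGS14}, \cite{EKS15}).

The measure $\m$ is locally doubling. By \cite{Raj12} and \cite{HK00}, on every ball $B$ of radius $r\leq1$ we have
\begin{equation}
\label{eq:Poincare}
\Big(\fint_B|f-f_B|^{\frac N{N-1}}\de\m\Big)^{\frac{N-1}N}\leq C(\kappa,N)\,r\fint_B|\nabla f|\de\m .
\end{equation}
The mean value $f_B$ can be omitted if $f$ vanishes on at least half of $B$.

We shall also use the coarea formula. Let $V$ be bounded and open, $f\in W^{1,p}(V)$, $I$ a compact interval, and $w\geq0$ bounded and continuous on $V\times I$. Then
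\begin{equation}
\label{eq:coarea}
\int_{V\cap\{f\in I\}}w(x,f(x))|\nabla f|\de\m=\int_I\int_Vw(\cdot,s)\de\Per(\{f>s\})\de s.
\end{equation}
This follows by applying the formula of \cite{Mir03} to truncations of $f$, because the total variation of $f$ is $|\nabla f|\m$ by \cite{GH16}. Total variations with a continuous nonnegative weight are lower semicontinuous in $L^1(V)$.

\begin{definition}
Let $\Omega\subset\X$ be open. A function $u\in W^{1,p}_{\rm loc}(\Omega)$ is \emph{$p$-subharmonic} if
\[
\int_{\{g>0\}}|\nabla u|^p\de\m\leq\int_{\{g>0\}}|\nabla(u-g)|^p\de\m
\]
for every nonnegative $g\in W^{1,p}(\Omega)$ with compact support.
\end{definition}

By convexity, this is equivalent to the weak inequality ${\rm div}(|\nabla u|^{p-2}\nabla u)\geq0$. The following facts need only doubling and the Poincar\'e inequality; see \cite[Chapters 7 and 8]{BB11}.

\begin{theorem}
\label{thm:subharmonic}
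The positive part of a $p$-subharmonic function is $p$-subharmonic. If $u\geq0$ is $p$-subharmonic in $\Omega$ and $B_{2r}(x)\subset\Omega$ with $r\leq1$, then
\begin{equation}
\label{eq:mean_value}
\esssup_{B_r(x)}u^p+r^p\fint_{B_r(x)}|\nabla u|^p\de\m\leq C(\kappa,N,p)\fint_{B_{2r}(x)}u^p\de\m .
\end{equation}
Moreover $u$ has an upper semicontinuous representative for which every $x\in\Omega$ is a Lebesgue point and $u(x)=\lim_{r\to0}\esssup_{B_r(x)}u$.
\end{theorem}

We always work with this representative. In particular, in Theorem \ref{thm:ACF} the identity $u_1u_2=0$ holds at every point.

For $f\in W^{1,2}_{\rm loc}(V)$ and $\alpha\in L^\infty_{\rm loc}(V)$, we write $\Delta f\leq\alpha$ \emph{weakly} in $V$ if $-\int\langle\nabla f,\nabla\xi\rangle\de\m\leq\int\alpha\xi\de\m$ for all nonnegative $\xi\in\Lip_c(V)$. The Laplacian comparison theorem \cite{Gig15} gives
\begin{equation}
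\label{eq:comparison}
\Delta\dist^2(\cdot,z)\leq C(\kappa,N)\qquad\text{weakly in }B_1(z).
\end{equation}
Let $P_t$ be the heat semigroup; it satisfies $\Lip(P_tf)\leq e^{\kappa t}\Lip(f)$ by \cite{AGS14}. The next statement is contained in \cite[Sections 3 and 4]{GMS24}. We use it both on $\X$ and on $\X\times\R$.

\begin{theorem}
\label{thm:GMS}
Let $V$ be bounded and open, let $f\in W^{1,2}_{\rm loc}(V)$ be bounded and continuous, and let $\alpha\in\R$. Conditions {\rm(i)} and {\rm(ii)} below are equivalent, and both follow from {\rm(iii)}.
\begin{itemize}
\item[\rm(i)] $\Delta f\leq\alpha$ weakly in $V$.
\item[\rm(ii)] For one, and then for every, Borel extension $\tilde f$ of $f$ with polynomial growth, we have $\limsup_{t\downarrow0}(P_t\tilde f(x)-f(x))/t\leq\alpha$ at every $x\in V$.
\item[\rm(iii)] If $V'\Subset V$ is open and $g\in C(\overline{V'})$ satisfies $\Delta g=\alpha$ in $V'$ and $g\leq f$ on $\partial V'$, then $g\leq f$ in $V'$.
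\end{itemize}
\end{theorem}

By (ii), a continuous function with $\Delta f\leq\alpha<0$ has no local minimum. Another consequence is that the Hopf--Lax formula propagates Laplacian bounds. This is due to \cite{MS21}, and we include the short proof of the version we need.

\begin{lemma}
\label{lem:HL}
Let $\psi$ be continuous on $\bar B_r(z_0)$, with $\Delta\psi\geq\alpha+\kappa$ weakly in $B_r(z_0)$ for some $\alpha\in\R$, and set
\[
\varphi(x):=\max_{z\in\bar B_r(z_0)}\big[\psi(z)-\dist(z,x)\big].
\]
Let $V$ be the set of points $x$ all of whose maximizers $z$ satisfy $z\in B_r(z_0)$ and $0<\dist(z,x)<1$. Then $V$ is open, $|\nabla\varphi|=1$ a.e.\ in $V$, and $\Delta\varphi\geq\alpha$ weakly in $V$.
\end{lemma}

\begin{proof}
Limits of maximizers are maximizers, so $V$ is open. Let $x\in V$ and let $z$ be a maximizer. The function $\varphi$ is $1$-Lipschitz and increases at unit rate along a geodesic from $x$ to $z$. Hence $\lip\varphi(x)=1$ and $\varphi(z)=\psi(z)$. Let $\tilde\psi$ equal $\psi$ in $B_r(z_0)$ and $\varphi$ elsewhere. Then $\tilde\psi\leq\varphi$, so
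\[
P_t\varphi(x)-\varphi(x)\geq P_t\tilde\psi(z)-\psi(z)-(e^{\kappa t}-1)\dist(z,x).
\]
Divide by $t$ and apply Theorem \ref{thm:GMS} to $-\psi$ and to $-\varphi$.
\end{proof}

\begin{definition}
A \emph{test function} on an open subset of $\X\times\R$ is a continuous function $\psi(z,s)$ with the following properties: $\partial_s\psi$ and $\partial_s^2\psi$ exist and are continuous; each slice $\psi(\cdot,s)$ is in $W^{1,2}_{\rm loc}$; and the weak Laplacians of the slices form a function $\Delta_z\psi$ that is continuous in $(z,s)$.
\end{definition}

\begin{lemma}
\label{lem:viscosity}
Let $f$ be Lipschitz on a bounded open set $W\subset\X\times\R$ and let $\alpha\in\R$. Suppose that $\Delta_z\psi+\partial_s^2\psi<\alpha$ at every point where a locally defined test function $\psi$ touches $f$ from below. Then $\Delta f\leq\alpha$ weakly in $W$.
\end{lemma}

\begin{proof}
We check (iii) of Theorem \ref{thm:GMS}. If it fails for some $g$ and $V'$, then $g-f$ attains its maximum only on a compact subset of $V'$. Let $g_h$ be the convolution of $g$ in the variable $s$ with a smooth kernel of width $h$. Testing $\Delta g=\alpha$ with the product of a function of $z$ and a translate of the kernel shows that $g_h$ is a test function with $\Delta_zg_h+\partial_s^2g_h=\alpha$. Since $g_h\to g$ locally uniformly, $g_h-f$ has a local maximum for small $h$. This contradicts the hypothesis.
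\end{proof}

Finally we introduce our Hopf--Lax function. Given a nonnegative $p$-subharmonic function $u$ on $\Omega$ and $\eps>0$, set
\begin{equation}
\label{eq:Q}
Q(z,s):=\inf_{x\in\Omega}\Big[\dist(z,x)+\frac{\big((s-u(x))^+\big)^2}{2\eps}\Big],\qquad(z,s)\in\X\times\R .
\end{equation}
This is the inf-convolution of $\delta(z,s)$ in the variable $s$. It is nonnegative, locally Lipschitz, and $1$-Lipschitz in $z$. If $Q(z,s)<1$ and $\bar B_1(z)\subset\Omega$, the infimum is attained, because $u$ is upper semicontinuous.

\section{Main results}
\label{sec:main}
We begin with the rigorous form of \eqref{eq:formal}. Apart from Theorem \ref{thm:subharmonic}, this is the only place where the proof of Theorem \ref{thm:ACF} uses the equation.

\begin{lemma}
\label{lem:core}
Let $u\geq0$ be $p$-subharmonic in an open set $\Omega\supset\bar B_1(z_0)$. Let $0<\dist(z_0,x_0)<1$ and $s_0:=u(x_0)$. Let $\psi$ be a test function near $(z_0,s_0)$ such that $\psi(z_0,s_0)=\dist(z_0,x_0)$, $\partial_s\psi(z_0,s_0)>0$ and
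\[
\psi(z,s)\leq\dist(z,x)\qquad\text{whenever }x\in\Omega\text{ and }u(x)\geq s.
\]
Then
\[
\Delta_z\psi+(p-1)\frac{\partial_s^2\psi}{(\partial_s\psi)^2}\leq\kappa\qquad\text{at }(z_0,s_0).
\]
\end{lemma}

\begin{proof}
Suppose not. Subtract from $\psi$ the function $\eta\big(\dist^2(z,z_0)+(s-s_0)^2\big)$, with $\eta>0$ small, and call the result $\psi$ again. By continuity and \eqref{eq:comparison}, there are $r>0$, $\alpha,\gamma\in\R$ and $0<m_-<m_+$ such that
\begin{equation}
\label{eq:strict}
c_0:=\min_{m\in[m_-,m_+]}m^{1-p}\Big(\alpha+(p-1)\frac\gamma{m^2}\Big)>0
\end{equation}
and, for $z\in\bar B_r(z_0)$ and $|s-s_0|\leq2r$,
\begin{gather}
\Delta\psi(\cdot,s)\geq\alpha+\kappa\ \text{ weakly in }B_r(z_0),\quad\partial_s^2\psi\geq\gamma,\quad m_-\leq\partial_s\psi\leq m_+,\quad2r<\psi<1-2r,\label{eq:psi1}\\
\psi(z,s)-\dist(z,x)\leq-\eta\big(\dist^2(z,z_0)+(s-s_0)^2\big)\qquad\text{whenever }u(x)\geq s.\label{eq:psi2}
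\end{gather}
We shall construct a competitor below $u$ with strictly smaller energy.

\emph{Step 1: the competitor.} Set
\[
\varphi(x,s)=\varphi^s(x):=\max_{z\in\bar B_r(z_0)}\big[\psi(z,s)-\dist(z,x)\big].
\]
This function is $1$-Lipschitz in $x$. Its difference quotients in $s$ lie in $[m_-,m_+]$, and $\varphi-\gamma s^2/2$ is convex in $s$. Moreover $\varphi(x_0,s_0)=0$.

Choose $c$ with $0<2c<\min\{r,\eta r^2\}$. For each $x$, the function $\varphi(x,\cdot)$ is differentiable outside a countable set. By Fubini's theorem we can therefore choose $c$ so that, for a.e.\ $x$, this function is differentiable at the point where it equals $-c$, if there is one.

Let $I:=[s_0-r,s_0+r]$, $B:=B_1(z_0)$ and
\[
\Sigma:=\{(x,s)\in\Omega\times I:\ u(x)\geq s,\ \varphi(x,s)\geq-2c\}.
\]
If $(x,s)\in\Sigma$ and $z$ is any maximizer for $\varphi(x,s)$, then \eqref{eq:psi2} gives $\dist(z,z_0)<r$, $|s-s_0|<r$ and $\varphi(x,s)\leq0$. Hence $\dist(z,x)=\psi(z,s)-\varphi(x,s)\in(2r,1-r)$. As $u$ is upper semicontinuous, $\Sigma$ is a compact subset of $B\times{\rm int}\,I$. By Lemma \ref{lem:HL}, for each $s\in I$ the slice $\Sigma_s$ has an open neighbourhood $V_s\subset B$ in which
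\begin{equation}
\label{eq:eikonal}
|\nabla\varphi^s|=1\quad\text{a.e.},\qquad\Delta\varphi^s\geq\alpha\quad\text{weakly}.
\end{equation}

Define
\[
U(x):=\inf\big(\{s\in I:\varphi(x,s)\geq-c\}\cup\{s_0+r\}\big),\qquad g:=\big(\min\{u,s_0+r\}-U\big)^+,
\]
and put $A:=\{g>0\}$ and $\tilde u:=u-g$. The function $U$ is Lipschitz. For $x\in A$ the segment $\{x\}\times[U(x),\min\{u(x),s_0+r\}]$ lies in $\Sigma$, so its endpoints are interior to $I$. Thus $g\in W^{1,p}(\Omega)$ has compact support in $B$, and on $A$ we have $\tilde u=U$ and $\varphi(x,U(x))=-c$. It follows that
\begin{equation}
\label{eq:levels}
\{\tilde u>s\}=\{u>s\}\cap\{\varphi^s<-c\}\qquad\text{for }s\in{\rm int}\,I.
\end{equation}
Since $U(x_0)<s_0=u(x_0)$ and $x_0$ is a Lebesgue point of $u$, we have $\m(A)>0$.

We claim that
\begin{equation}
\label{eq:gradU}
|\nabla U|(x)=\frac1{\partial_s\varphi(x,U(x))}\qquad\text{for a.e. }x\in A.
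\end{equation}
Let $x\in A$ be such that the derivative on the right exists. For $x'$ near $x$ we have $\varphi(x',U(x'))=-c$, and so $|\varphi(x,U(x'))-\varphi(x,U(x))|\leq\dist(x,x')$. This bounds $\lip U(x)$ from above by the right-hand side of \eqref{eq:gradU}. Next let $z$ be a maximizer for $\varphi(x,U(x))$. Then $\psi(z,\cdot)-\dist(z,x)$ touches $\varphi(x,\cdot)$ from below at $U(x)$, so the two functions have the same derivative there. For $x'$ near $x$ on a geodesic from $x$ to $z$,
\[
\psi(z,U(x'))-\dist(z,x')\leq-c=\psi(z,U(x))-\dist(z,x),
\]
that is, $\psi(z,U(x))-\psi(z,U(x'))\geq\dist(x,x')$. This gives the opposite bound and proves \eqref{eq:gradU}.

\emph{Step 2: comparison of weighted perimeters.} For $0<h<r$ and $s\in I$ set
\[
m_h(x,s):=\frac{\varphi(x,s+h)-\varphi(x,s)}h\in[m_-,m_+],\qquad w(x,s)=w^s(x):=m_h(x,s)^{1-p}.
\]
Both functions are Lipschitz. In $V_s$ we have $|\nabla\varphi^{s+h}|\leq1=|\nabla\varphi^s|$, hence $\langle\nabla m_h(\cdot,s),\nabla\varphi^s\rangle\leq0$ and $\langle\nabla w^s,\nabla\varphi^s\rangle\geq0$. Testing \eqref{eq:eikonal} with $w^s\xi$, we obtain
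\begin{equation}
\label{eq:weighted}
-\int w^s\langle\nabla\varphi^s,\nabla\xi\rangle\de\m\geq\alpha\int w^s\xi\de\m
\end{equation}
for nonnegative $\xi\in\Lip_c(V_s)$. By density, this holds for all nonnegative $\xi\in W^{1,p}$ with compact support in $V_s$.

For an integer $k>1/c$ let
\[
\sigma_{s,k}:=\min\{1,k(u-s)^+\},\qquad\tau_{s,k}:=\min\{1,k(-c-\varphi^s)^+\},\qquad\xi_{s,k}:=(\sigma_{s,k}-\tau_{s,k})^+ .
\]
The function $\xi_{s,k}$ vanishes outside $\Sigma_s$. In $V_s$ we have
\[
|\nabla\sigma_{s,k}|\geq-\langle\nabla\sigma_{s,k},\nabla\varphi^s\rangle,\qquad|\nabla\tau_{s,k}|=-\langle\nabla\tau_{s,k},\nabla\varphi^s\rangle.
\]
Therefore \eqref{eq:weighted} yields
\[
\int_Bw^s|\nabla\sigma_{s,k}|\de\m\geq\int_Bw^s\big|\nabla\min\{\sigma_{s,k},\tau_{s,k}\}\big|\de\m+\alpha\int_Bw^s\xi_{s,k}\de\m .
\]
By \eqref{eq:levels} and lower semicontinuity, for $s\in{\rm int}\,I$ we get
\[
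\liminf_{k\to\infty}\int_Bw^s|\nabla\sigma_{s,k}|\de\m\geq\int_Bw^s\de\Per(\{\tilde u>s\})+\alpha\int_{\{\tilde u\leq s<u\}}w^s\de\m .
\]
We integrate over $s\in I$, using Fatou's lemma on the left and \eqref{eq:coarea} on the right. Since $|\nabla\sigma_{s,k}|=k|\nabla u|\chi_{\{s<u<s+1/k\}}$, the double integrals on the left converge to $\int_{B\cap\{u\in I\}}w(x,u)|\nabla u|\de\m$. The contributions of $B\setminus A$ to the two sides cancel, and we are left with
\begin{equation}
\label{eq:calibration}
\int_Aw(x,u)|\nabla u|\de\m\geq\int_Aw(x,U)|\nabla U|\de\m+\alpha\int_A\int_{U(x)}^{u(x)}w(x,s)\de s\de\m .
\end{equation}

\emph{Step 3: comparison of energies.} Young's inequality gives, on $A$,
\[
\tfrac1p|\nabla u|^p\geq w(x,u)|\nabla u|-\tfrac{p-1}p\,m_h(x,u)^{-p}.
\]
The convexity of $\varphi-\gamma s^2/2$ implies $\partial_sm_h\geq\gamma$, and hence
\[
-\tfrac{p-1}p\,m_h(x,u)^{-p}\geq-\tfrac{p-1}p\,m_h(x,U)^{-p}+(p-1)\gamma\int_{U(x)}^{u(x)}m_h(x,s)^{-p-1}\de s.
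\]
Combining these inequalities with \eqref{eq:calibration} and \eqref{eq:strict}, we find
\[
\frac1p\int_A|\nabla u|^p\de\m\geq\int_A\Big[m_h(x,U)^{1-p}|\nabla U|-\tfrac{p-1}p\,m_h(x,U)^{-p}\Big]\de\m+c_0\int_Ag\de\m .
\]
By \eqref{eq:gradU}, as $h\to0$ the bracket converges boundedly a.e.\ to $\frac1p|\nabla U|^p$. Since $U=u-g$ on $A$ and $\int_Ag\de\m>0$, this contradicts the $p$-subharmonicity of $u$.
\end{proof}

The inf-convolution in \eqref{eq:Q} allows us to freeze the coefficient of $\partial_s^2$. The outcome is a linear inequality on $\X\times\R$ in which $p$ no longer appears.

\begin{lemma}[Linearization]
\label{lem:linear}
Let $u\geq0$ be $p$-subharmonic in $\Omega\supset\bar B_2(z_0)$, let $Q$ be given by \eqref{eq:Q}, and assume $Q(z_0,s_0)<1$. Suppose there is $m>0$ such that every minimizer $x$ for $Q(z_0,s_0)$ satisfies
\[
x\neq z_0,\qquad s_0-u(x)=\eps m .
\]
Let $a=\sqrt{p-1}$. Then, for every $\lambda>1$ close enough to $1$, the function
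\[
\widehat Q(z,\theta):=Q\Big(z,s_0+\frac{\lambda a}m\,\theta\Big)
\]
satisfies, in a neighbourhood of $(z_0,0)$ in $\X\times\R$,
\[
a\leq\partial_\theta\widehat Q\leq2a\quad\text{a.e.},\qquad\Delta\widehat Q\leq\kappa+1\quad\text{weakly}.
\]
\end{lemma}

\begin{proof}
Let $(z_n,s_n)\to(z_0,s_0)$ and let $x_n$ be corresponding minimizers. Along a subsequence $x_n$ converges to some $x$, which is a minimizer for $Q(z_0,s_0)$ by semicontinuity. Thus $\dist(z_n,x_n)\to\dist(z_0,x)>0$, and
\[
\frac{\big((s_n-u(x_n))^+\big)^2}{2\eps}=Q(z_n,s_n)-\dist(z_n,x_n)\longrightarrow\frac{\eps m^2}2 .
\]
Consequently, given $\lambda\in(1,\sqrt2)$, there is a neighbourhood $W$ of $(z_0,s_0)$ such that for $(z,s)\in W$ we have $\bar B_1(z)\subset\Omega$, $Q(z,s)<1$, and every minimizer $x$ satisfies
\[
0<\dist(z,x)<1,\qquad\frac{s-u(x)}\eps\in[m/\lambda,\lambda m].
\]

Fix $(z_1,s_1)\in W$ and a minimizer $x_1$, and put $m':=(s_1-u(x_1))/\eps$. The parabola $s\mapsto\dist(z_1,x_1)+(s-u(x_1))^2/(2\eps)$ touches $Q(z_1,\cdot)$ from above at $s_1$. Hence $\partial_sQ(z_1,s_1)=m'$ if this derivative exists, which gives the bounds on $\partial_\the\widehat Q$. For the same reason, a test function $\psi$ touching $Q$ from below at $(z_1,s_1)$ has $\partial_s\psi=m'$ and $\partial_s^2\psi\leq1/\eps$ at that point.

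If $(z,s)$ is close to $(z_1,u(x_1))$ and $u(x)\geq s$, then
\[
\psi(z,s+\eps m')-\frac{\eps (m')^2}2\leq Q(z,s+\eps m')-\frac{\eps (m')^2}2\leq\dist(z,x),
\]
with equality for $(z,s,x)=(z_1,u(x_1),x_1)$. Lemma \ref{lem:core} applies to the function on the left and gives
\[
\Delta_z\psi+a^2\frac{\partial_s^2\psi}{(\partial_s\psi)^2}\leq\kappa\qquad\text{at }(z_1,s_1).
\]
The quotient is unchanged when we pass to the variable $\theta$. In that variable $a\leq\partial_\theta\psi\leq\lambda^2a$ and $\partial_\theta^2\psi\leq\lambda^2a^2/(\eps m^2)$. Therefore
\[
\Delta_z\psi+\partial_\theta^2\psi\leq\kappa+\Big(1-\frac{a^2}{(\partial_\theta\psi)^2}\Big)\partial^2_\theta\psi\leq\kappa+(1-\lambda^{-4})\frac{\lambda^2a^2}{\eps m^2}.
\]
The right-hand side is less than $\kappa+1$ when $\lambda$ is close to $1$, and we conclude by Lemma \ref{lem:viscosity}.
\end{proof}

We now consider two functions together. Put
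\[
S:=a+b,\qquad\bar a:=a/S,\qquad\bar b:=b/S,\qquad\rho(s,t):=s^{\bar a}t^{\bar b}.
\]
For $\beta\in\{0,\frac14\}$ define $\omega_\beta$ on $[0,1]$ by $\omega_\beta(0)=0$ and $\omega_\beta'(D)=1+\int_D^1\tau^{\beta-1}\de\tau$. On $(0,1]$ we have
\begin{equation}
\label{eq:omega}
\omega_\beta''(D)=-D^{\beta-1},\qquad1\leq\omega_\beta'(D)\leq1+|\log D|,\qquad\omega_0(D)\leq2\sqrt D,\qquad\omega_{1/4}(D)\leq5D.
\end{equation}
The next proposition will be applied twice, first with $\beta=0$ and then with $\beta=\frac14$.

\begin{proposition}
\label{prop:improvement}
Let $u_1,u_2:B_4(\bar z)\to[0,1]$ be $p$-subharmonic and $q$-subharmonic respectively, with $u_1u_2=0$. Let $\beta\in\{0,\frac14\}$ and $M\geq1$, and assume that
\begin{equation}
\label{eq:apriori}
\rho(u_1(x),u_2(y))\leq M\dist(x,y)^{2\beta}\qquad\text{for all distinct }x,y\in B_2(\bar z).
\end{equation}
Then there is $L=L(\kappa,N,p,q,M)$ such that
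\[
\rho(u_1(\bar z),u_2(\bar y))\leq2L\,\omega_\beta(\dist(\bar z,\bar y))\qquad\text{for all }\bar y\in B_1(\bar z).
\]
\end{proposition}

\begin{proof}
For $r_1,r_2\geq0$ with $D:=r_1+r_2\in(0,1]$ set
\[
\Theta(r_1,r_2):=\omega_\beta(D)+\eta\,\Pi(r_1,r_2),\qquad\Pi(r_1,r_2):=D^{\beta-1}(r_1-r_2)^2,
\]
and let $\Theta(0,0):=0$. The term $\Pi$ will keep the minimum point constructed below away from both level sets. By homogeneity, $|\nabla\Pi|\leq C_0D^\beta$ and $|\nabla^2\Pi|\leq C_0D^{\beta-1}$ for an absolute constant $C_0\geq1$. Fix $\eta=\eta(S)>0$ so small that
\begin{equation}
\label{eq:eta}
\eta C_0\leq\tfrac12,\qquad\eta C_0(2+4S^2)+8S^2\eta^2\leq\tfrac12S^2 .
\end{equation}
Denoting partial derivatives of $\Theta$ by subscripts, we have
\begin{equation}
\label{eq:Theta}
D\leq\Theta\leq2\omega_\beta(D),\qquad\tfrac12\leq\Theta_i\leq2+|\log D|,\qquad\Theta_1-\Theta_2=4\eta D^{\beta-1}(r_1-r_2).
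\end{equation}

Let $L\geq4$ and suppose that, for some $\bar y\in B_1(\bar z)$,
\[
\mu:=\rho(u_1(\bar z),u_2(\bar y))-2L\,\omega_\beta(\dist(\bar z,\bar y))>0 .
\]
We shall reach a contradiction if $L$ is large in terms of $\kappa,N,p,q,M$. The parameter $\eps\in(0,\frac12)$ will be chosen small depending also on $\mu,u_1,u_2$.

\emph{Step 1: a minimum point.} Let $Q_1,Q_2$ be the functions \eqref{eq:Q} associated with $u_1,u_2$ on $\Omega=B_4(\bar z)$. Consider
\[
F(z,s,t):=L\,\Theta\big(Q_1(z,s),Q_2(z,t)\big)+4\dist^2(z,\bar z)-\rho(s,t)
\]
on the set where $\dist(z,\bar z)\leq1$, $s,t\geq0$ and $Q_1(z,s)+Q_2(z,t)\leq1$. On this set $s,t\leq1+\sqrt{2\eps}\leq2$. It is therefore compact, and $F$ attains its minimum at some $(z_0,s_0,t_0)$. The value at $(\bar z,u_1(\bar z),u_2(\bar y))$ shows that the minimum is at most $-\mu$.

From now on $r_1:=Q_1(z_0,s_0)$, $r_2:=Q_2(z_0,t_0)$, $D:=r_1+r_2$ and $\rho_0:=\rho(s_0,t_0)$. We have
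\begin{equation}
\label{eq:at_min}
\mu+LD+4\dist^2(z_0,\bar z)\leq\rho_0\leq2 .
\end{equation}
Hence $D\leq2/L$, $\dist(z_0,\bar z)<1$, and $s_0,t_0\geq s_*$ for some $s_*>0$ independent of $\eps$. In particular the minimum is interior.

Let $x$ and $y$ be any minimizers for $Q_1(z_0,s_0)$ and $Q_2(z_0,t_0)$; they lie in $B_2(\bar z)$. If $\sqrt{2\eps}\leq s_*/2$, then $u_1(x)\geq s_0/2$ and $u_2(y)\geq t_0/2$. The two sets $\{u_i\geq s_*/2\}\cap\bar B_2(\bar z)$ are compact and disjoint. Their distance $D_*>0$ does not depend on $\eps$, and
\begin{equation}
\label{eq:Dlower}
D\geq\dist(x,y)\geq D_* .
\end{equation}
Moreover \eqref{eq:at_min} and \eqref{eq:apriori} give $4\dist^2(z_0,\bar z)\leq\rho_0\leq2MD^{2\beta}$, so
\begin{equation}
\label{eq:cutoff}
\dist(z_0,\bar z)\leq\sqrt M\,D^\beta .
\end{equation}

The $C^1$ function $s\mapsto\dist(z_0,x)+((s-u_1(x))^+)^2/(2\eps)$ touches $Q_1(z_0,\cdot)$ from above at $s_0$. Since $\Theta_1>0$, substituting it for $Q_1$ in $F$ preserves the local minimum in $s$. Differentiating, and arguing in the same way in $t$, we get
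\begin{equation}
\label{eq:slopes}
\frac{s_0-u_1(x)}\eps=m_1:=\frac{\bar a\rho_0}{s_0L\Theta_1},\qquad\frac{t_0-u_2(y)}\eps=m_2:=\frac{\bar b\rho_0}{t_0L\Theta_2},
\end{equation}
where $\Theta_i$ is evaluated at $(r_1,r_2)$. The numbers $m_1,m_2$ lie in $(0,1/s_*]$ and do not depend on the choice of the minimizers.

\emph{Step 2: no minimizer equals $z_0$.} Take $\eps$ so small that $\eps/(2s_*^2)\leq D_*/4$, and suppose that $x=z_0$. By \eqref{eq:Dlower} and \eqref{eq:slopes}, $r_1=\eps m_1^2/2\leq D/4$. Hence $r_2\geq3D/4$ and $\dist(z_0,y)=r_2-\eps m_2^2/2>0$. Let $z_h$ be the point at distance $h$ from $z_0$ on a geodesic to $y$. Then
\[
Q_1(z_h,s_0)\leq r_1+h,\qquad Q_2(z_h,t_0)\leq r_2-h .
\]
Letting $h\downarrow0$ and using minimality, \eqref{eq:Theta} and \eqref{eq:cutoff}, we obtain
\[
0\leq L(\Theta_1-\Theta_2)+8\dist(z_0,\bar z)\leq\big(-2\eta L+8\sqrt M\big)D^\beta .
\]
This is impossible if $L>4\sqrt M/\eta$. The case $y=z_0$ is symmetric.

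\emph{Step 3: the contradiction.} Lemma \ref{lem:linear} now applies to both $Q_1$ and $Q_2$. For a common $\lambda\in(1,\sqrt2)$, set
\[
s(\theta):=s_0+\frac{\lambda a}{m_1}\theta,\quad t(\theta):=t_0+\frac{\lambda b}{m_2}\theta,\quad\widehat Q_1(z,\theta):=Q_1(z,s(\theta)),\quad\widehat Q_2(z,\theta):=Q_2(z,t(\theta)).
\]
In a neighbourhood of $(z_0,0)$ in $\X\times\R$ we then have
\[
\Delta\widehat Q_i\leq\kappa+1,\qquad|\nabla(\widehat Q_1+\widehat Q_2)|^2\geq S^2,\qquad|\nabla\widehat Q_1|^2+|\nabla\widehat Q_2|^2\leq2+4S^2 .
\]
The functions $\Theta_i(\widehat Q_1,\widehat Q_2)$ are positive and Lipschitz there, so the chain rule applies to the weak inequalities. With $\widehat D:=\widehat Q_1+\widehat Q_2$, it gives
\begin{equation}
\label{eq:chain}
\begin{split}
\Delta\,\Theta(\widehat Q_1,\widehat Q_2)&\leq(\kappa+1)\sum_i\Theta_i(\widehat Q_1,\widehat Q_2)+\sum_{i,j}\Theta_{ij}(\widehat Q_1,\widehat Q_2)\langle\nabla\widehat Q_i,\nabla\widehat Q_j\rangle\\
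&\leq2(\kappa+1)(2+|\log\widehat D|)-\big(S^2-\eta C_0(2+4S^2)\big)\widehat D^{\beta-1}.
\end{split}
\end{equation}

The choice of the exponents $\bar a,\bar b$ enters in the next computation. By \eqref{eq:slopes},
\[
\frac{s'}{s_0}=\frac{\lambda SL\Theta_1}{\rho_0},\qquad\frac{t'}{t_0}=\frac{\lambda SL\Theta_2}{\rho_0}.
\]
Thus the line $(s(\theta),t(\theta))$ is almost radial, and $\rho$ is linear in the radial direction. Precisely, using $\rho_0\geq LD$, $|\Theta_1-\Theta_2|\leq4\eta D^\beta$ and $ab\leq S^2/4$,
\begin{equation}
\label{eq:rho}
-\frac{\mathrm d^2}{\mathrm d\theta^2}\Big|_{\theta=0}\rho(s(\theta),t(\theta))=\bar a\bar b\rho_0\Big(\frac{s'}{s_0}-\frac{t'}{t_0}\Big)^2=\frac{\lambda^2abL^2(\Theta_1-\Theta_2)^2}{\rho_0}\leq8S^2\eta^2LD^{\beta-1}.
\end{equation}

Let $G(z,\theta):=F(z,s(\theta),t(\theta))$. By \eqref{eq:chain}, \eqref{eq:rho}, \eqref{eq:comparison} and \eqref{eq:eta}, near $(z_0,0)$ the Laplacian of $G$ is weakly bounded above by a continuous function whose value at $(z_0,0)$ is at most
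\[
L\Big[2(\kappa+1)(2+|\log D|)-\tfrac12S^2D^{\beta-1}\Big]+C(\kappa,N).
\]
Since $D\leq2/L$ and $D^{\beta-1}\geq D^{-3/4}$, this number is negative once $L$ is large in terms of $\kappa,N,S$. But $G$ has a local minimum at $(z_0,0)$, which contradicts Theorem \ref{thm:GMS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ACF}]
We may assume that neither function vanishes identically. After rescaling the distance and the two functions, we may also assume that $R=12$ and $\|u_i\|_\infty=1$.

Hypothesis \eqref{eq:apriori} holds with $\beta=0$ and $M=1$. Proposition \ref{prop:improvement} and \eqref{eq:omega} give
\[
\rho(u_1(x),u_2(y))\leq C\sqrt{\dist(x,y)}\qquad\text{for }x,y\in B_8(o),
\]
the case $\dist(x,y)\geq1$ being trivial. This is \eqref{eq:apriori} with $\beta=\frac14$, for every $\bar z\in B_6(o)$. A second application gives
\[
\rho(u_1(x),u_2(y))\leq C\dist(x,y)\qquad\text{for }x,y\in B_6(o).
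\]
Raising this to the power $S$ proves \eqref{eq:two_point}.

For $r\leq r'/2$, the bound $\Phi(r)\leq C\Phi(r')$ follows from \eqref{eq:two_point} applied in $B_{r'}(o)$. For $r'/2<r\leq r'$ it is trivial. Finally, by the rescaled form of \eqref{eq:mean_value}, the left-hand side of \eqref{eq:energy_form} is at most $C\Phi(2r)$.
\end{proof}

\paragraph{Remark.}
Suppose that $u\geq0$ is bounded and that both $u$ and $-u$ are $p$-subharmonic in $B_R(o)$. Applying \eqref{eq:two_point} to $(u-c)^\pm$, with $c=(u(x)+u(y))/2$, gives
\begin{equation}
\label{eq:pharmonic}
|u(x)-u(y)|\leq C\,\frac{\dist(x,y)}R\sup_{B_R(o)}u\qquad\text{for }x,y\in B_{R/2}(o).
\end{equation}
We make no claim of novelty for this bound; see \cite{BV25} and later work of Schulz and Violo for the regularity of $p$-harmonic functions on $\RCD$ spaces. We record it so that the next proof is self-contained.

\medskip
We turn to the functional \eqref{eq:J}. Let $u$ be a local minimizer and let $g\geq0$ be a function in $W^{1,p}(\Omega)$ with compact support. The competitor $(u^+-g)^+-u^-$ has the same negative part as $u$, and its positivity set is contained in that of $u$. Since $\lambda_+\geq0$ and $|\nabla(u^+-g)^+|\leq|\nabla(u^+-g)|$, it follows that $u^+$ is $p$-subharmonic. Likewise $u^-$ is $q$-subharmonic. Both functions are therefore locally bounded and defined at every point, and Theorem \ref{thm:ACF} applies to them.

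\begin{lemma}
\label{lem:growth}
Let $u$ be a local minimizer of \eqref{eq:J} in $B_1(o)$, with $|u|\leq1$ and $\Lambda\leq1$. If $x\in B_{1/4}(o)$ and $u^+(x)=0$, then
\[
u^+(y)\leq C(\kappa,N,p,q)\,\dist(x,y)\qquad\text{for all }y\in B_1(o).
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $\kappa,N,p,q$. Write $B_r:=B_r(x)$ and $M(r):=r^{-1}\sup_{B_r}u^+$. Since $M(r)\leq16$ for $r\in[\frac1{16},\frac18]$, it suffices to find $M_0$ such that
\[
M(r)\leq\max\{M_0,M(2r)\}\qquad\text{for all }r\leq\tfrac1{16}.
\]
Suppose that this fails for some $r$. Then $\sup_{B_{2r}}u^+\leq2\sup_{B_r}u^+$, so \eqref{eq:mean_value} gives a constant $c>0$ such that
\begin{equation}
\label{eq:portion}
\m\big(B_{2r}\cap\{u\geq cM_0r\}\big)\geq c\,\m(B_{2r}).
\end{equation}
By Theorem \ref{thm:ACF}, $M_0^a\,(r^{-1}\sup_{B_{4r}}u^-)^b\leq C$. For $M_0$ large we thus have $u\geq-r$ in $B_{4r}$. This is the only use of the theorem in the present lemma.

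Let $\zeta$ be Lipschitz with $\zeta\leq-r$ outside $B_{3r}$. Replacing $u$ by $\max\{u,\zeta\}$ in $B_{4r}$ gives an admissible competitor, so
\begin{equation}
\label{eq:barrier}
\int_{B_{4r}\cap\{u<\zeta\}}|\nabla u^+|^p+|\nabla u^-|^q\de\m\leq\int_{B_{4r}\cap\{u<\zeta\}}|\nabla\zeta^+|^p+|\nabla\zeta^-|^q+1\de\m .
\end{equation}

We first show that $\vartheta:=\m(B_{2r}\cap\{u\leq r\})/\m(B_{2r})$ is small. For $k\geq1$, let $\zeta$ be the piecewise affine function of $\dist(\cdot,x)$ which equals $kr$ up to distance $2r$, vanishes at distance $5r/2$, and equals $-r$ from distance $3r$ on. Then $|\nabla\zeta^+|\leq2k$ and $|\nabla\zeta^-|\leq2$. By \eqref{eq:barrier} and doubling,
\[
\int_{B_{2r}\cap\{u<kr\}}|\nabla u^+|^p\de\m\leq Ck^p\,\m(B_{2r}).
\]
Let $n$ be the largest integer with $2^n\leq cM_0$. For $0\leq j<n$ set
\[
f_j:=\min\{(u-2^jr)^+,2^jr\},\qquad\vartheta_j:=\frac{\m(B_{2r}\cap\{2^jr<u<2^{j+1}r\})}{\m(B_{2r})}.
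\]
The function $f_j$ vanishes on $\{u\leq r\}$ and equals $2^jr$ on the set in \eqref{eq:portion}. By \eqref{eq:Poincare} and H\"older's inequality,
\[
c\,\vartheta\,2^jr\leq Cr\fint_{B_{2r}}|\nabla f_j|\de\m\leq C\,2^jr\,\vartheta_j^{1-1/p}.
\]
Some $\vartheta_j$ is at most $1/n$. Hence $\vartheta\leq Cn^{-(1-1/p)}$, which tends to $0$ as $M_0\to\infty$. In particular we may assume $\vartheta\leq\frac12$.

Now take $\zeta:=r-2\dist(\cdot,B_r)$ and $f:=(\zeta-u)^+$ on $B_{4r}$. Then $\{f>0\}\subset B_{2r}\cap\{u\leq r\}$. For $k\geq0$ we apply \eqref{eq:barrier} to $\zeta-k$. Since $|\nabla u|\leq1+|\nabla u^+|^p+|\nabla u^-|^q$, this gives
\[
\int_{B_{2r}}|\nabla(f-k)^+|\de\m\leq C\,\m(\{f>k\}).
\]
Set $Y(k):=\fint_{B_{2r}}(f-k)^+\de\m$ and $\nu(k):=\m(\{f>k\})/\m(B_{2r})$, so that $Y'=-\nu$ a.e.\ and $\nu\leq\vartheta$. By H\"older's inequality and \eqref{eq:Poincare},
\[
Y\leq Cr\,\nu^{1+1/N}.
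\]
As long as $Y$ is positive, $Y^{1/(N+1)}$ therefore decreases at rate at least $(Cr)^{-N/(N+1)}/(N+1)$. Consequently
\[
\esssup f\leq(N+1)(Cr)^{\frac N{N+1}}Y(0)^{\frac1{N+1}}\leq(N+1)\,Cr\,\vartheta^{1/N}.
\]
For $M_0$ large this is at most $r/2$, so $u\geq r/2$ a.e.\ in $B_r$. This contradicts $u^+(x)=0$, because $x$ is a Lebesgue point of $u^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lipschitz}]
Let $E$ be the quantity in parentheses on the right-hand side of the estimate. We may assume that $E>0$. Replace $\dist$ by $\dist/R$ and $u$ by
\[
\frac{u^+}{RE^{1/p}}-\frac{u^-}{RE^{1/q}}.
\]
The new function is a local minimizer of \eqref{eq:J} with coefficients $\lambda_\pm/E$, and it satisfies the hypotheses of Lemma \ref{lem:growth}. By symmetry it is enough to prove that
\begin{equation}
\label{eq:goal}
u^+(y)-u^+(y')\leq C\dist(y,y')\qquad\text{for all }y,y'\in B_{1/8}(o).
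\end{equation}

By Lemma \ref{lem:growth}, the set $Z:=\{u^+=0\}\cap B_{1/4}(o)$ is relatively closed in $B_{1/4}(o)$. Adding to $u$ a nonnegative function with compact support in the open set $B_{1/4}(o)\setminus Z$ changes neither $\{u>0\}$ nor $u^-$. Hence $-u$, as well as $u$, is $p$-subharmonic in that set.

If $y\in Z$, then \eqref{eq:goal} is trivial. Otherwise let $\ell:=\min\{\dist(y,Z),\frac18\}>0$. We have $u^+\leq C\ell$ in $B_\ell(y)$: this follows from Lemma \ref{lem:growth} if $\ell<\frac18$, and from $u^+\leq1$ if $\ell=\frac18$. If $\dist(y,y')\geq\ell/2$, then $u^+(y)\leq2C\dist(y,y')$, which gives \eqref{eq:goal}. If $\dist(y,y')<\ell/2$, then \eqref{eq:goal} follows from \eqref{eq:pharmonic} applied in $B_\ell(y)$.
\end{proof}

\end{document}
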